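\documentclass[reqno, 11pt, a4paper]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Var}{Var}
\def\Ex{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\Q{\mathcal{Q}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\begin{document}

\title{The Tur\'an number of tight cycles in $3$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
S\'os and Verstra\"ete asked how many edges an $n$-vertex uniform hypergraph can have without containing a tight cycle.
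We solve this problem for $3$-uniform hypergraphs up to a constant factor: the answer is $\Theta(n^2 \log n/\log\log n)$.
The lower bound is a construction of B.~Janzer, and we prove the matching upper bound, improving Letzter's bound of $O(n^2 \log^5 n)$.

Our main tools are a weighting of the edges which satisfies a logarithmic Sobolev inequality, and a method for growing tight paths which are longer than the codegree.
\end{abstract}

\maketitle

\section{Introduction}

A graph on $n$ vertices with $n$ edges contains a cycle, and trees show that $n-1$ edges are not enough.
We study the corresponding problem for $k$-graphs, that is, hypergraphs whose edges have exactly $k$ vertices.
For $s > k$, the \emph{tight cycle} $C^k_s$ has vertex set $\mathbb{Z}_s$, and its edges are the $s$ intervals of size~$k$.
Let $\C^k = \{C^k_s : s > k\}$.
Given a $k$-graph or a family of $k$-graphs $\mathcal{F}$, the \emph{Tur\'an number} $\ex(n, \mathcal{F})$ is the largest number of edges in an $\mathcal{F}$-free $k$-graph on $n$ vertices.

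\subsection{Tight cycles of a given length}

Han, Lo and Sanhueza-Matamala~\cite{HLS} investigated the minimum codegree which forces a copy of $C^k_s$, a $C^k_s$-covering or a perfect $C^k_s$-tiling.
If $k$ does not divide $s$, then all three thresholds are linear in~$n$; see Ma and Rong~\cite{MaRong} for recent results on the first one.
If $k$ divides $s$, then $C^k_s$ is $k$-partite, and a theorem of Erd\H{o}s~\cite{Erdos} gives $\ex(n, C^k_s) \le n^{k-c}$ for some $c = c(k,s) > 0$ and all large $n$.
Beneath these problems lies a more basic one: how dense must a $k$-graph be to contain any tight cycle at all?

\subsection{Tight cycles of arbitrary length}

The edges containing a fixed vertex span no tight cycle, so $\ex(n, \C^k) \ge \binom{n-1}{k-1}$.
S\'os and, independently, Verstra\"ete (see~\cite{MPS, Verstraete}) asked for the value of $\ex(n,\C^k)$ and suggested that equality holds.
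For $k \ge 3$, Huang and Ma~\cite{HuangMa} improved the lower bound by a constant factor.
B.~Janzer then showed that even its order is too small.

\begin{theorem}[B.~Janzer~\cite{Janzer}] \label{thm:lower}
For each fixed $k \ge 3$, $\ex(n, \C^k) = \Omega(n^{k-1} \log n / \log\log n)$.
\end{theorem}

As for upper bounds, Verstra\"ete proved that $\ex(n, \C^3) = O(n^{5/2})$ (see~\cite{SudakovTomon}).
Sudakov and Tomon~\cite{SudakovTomon} showed that $\ex(n, \C^k) \le n^{k-1} e^{O(\sqrt{\log n})}$, and Letzter~\cite{Letzter} reduced this to $O(n^{k-1} \log^5 n)$.
Our main result is that Janzer's bound is tight for $3$-graphs.

\begin{theorem} \label{thm:main}
There exists $K$ such that, for all sufficiently large $n$, every $3$-graph on $n$ vertices with at least $K n^2 \log n / \log\log n$ edges contains a tight cycle.
Consequently,
\[ \ex(n, \C^3) = \Theta\left( \frac{n^2 \log n}{\log\log n} \right). \]
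\end{theorem}

By removing cycles greedily, we see that every $3$-graph has edge-disjoint tight cycles covering all but $O(n^2 \log n/\log\log n)$ edges, and this is best possible.

\subsection{Rainbow cycles}

A related problem of Keevash, Mubayi, Sudakov and Verstra\"ete~\cite{KMSV} asks for the average degree which forces a rainbow cycle in a properly edge-coloured graph.
Hypercubes give a lower bound of order $\log n$.
Alon, Buci\'c, Sauermann, Zakharov and Zamir~\cite{ABSZZ} proved an upper bound of order $\log n \log\log n$, and Lin~\cite{Lin} gave a short proof.
From these papers we take the idea of following the set which can be reached using a random set of colours (for us, vertices).
However, the codegree in Theorem~\ref{thm:main} is $o(\log n)$, where the analogous statement on rainbow cycles is false.
So the proof has to use more of the structure of hypergraphs.

\subsection{Organisation of the paper}

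Section~\ref{sec:notation} contains notation and a sketch of the proof.
In Section~\ref{sec:palettes} we deal with the $3$-graphs which locally resemble Janzer's construction.
For the remaining $3$-graphs, we construct a weighting of the edges in Section~\ref{sec:weighting}.
In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from two lemmas, which are proved in Sections~\ref{sec:walk} and~\ref{sec:reach}.
Section~\ref{sec:remarks} lists some open problems.

\section{Notation and sketch of the proof} \label{sec:notation}

Logarithms are natural, and $n$ is always sufficiently large.
Asymptotic notation refers to $n \to \infty$ and is uniform over all other choices.
We write $S + x = S \cup \{x\}$, $S - x = S \setminus \{x\}$ and $a^+ = \max\{a, 0\}$.
Set
\[ A = 14^6, \qquad \eps = \frac{1}{2A}, \qquad d = \left\lceil \frac{10^5 \log n}{\eps \log\log n} \right\rceil, \qquad M = d^{1.1}. \]
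We will often use that $\log n = d^{1 + o(1)}$.

Let $H$ be a $3$-partite $3$-graph with classes $V_1, V_2, V_3$, indexed modulo~$3$.
A \emph{pair} is a set of two vertices which is contained in an edge.
Let $N(uv) = \{x : uvx \in E(H)\}$ and $\deg(uv) = |N(uv)|$.
For an edge $e$, let $e_i$ denote the pair $e \setminus V_i$.
When the order of a pair $uv$ matters, we take $u \in V_i$ and $v \in V_{i+1}$.
A \emph{tight path from $v_0v_1$ to $v_{t-1}v_t$} is a sequence $v_0 \dotsb v_t$ of distinct vertices, with $t \ge 1$, in which any three consecutive vertices form an edge.
Let $S_q$ be the random set containing each vertex independently with probability~$q$.

We use the bounded differences inequality~\cite{McDiarmid}.
It states that if $f$ is a function of independent variables, and changing the $i$th variable changes $f$ by at most $c_i$, then $\Prob(f \ge \Ex f + u) \le \exp(-2u^2/\sum c_i^2)$ for $u > 0$.
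We also need the following standard bound.

\begin{lemma} \label{lem:martingale}
Let $\xi_1, \dotsc, \xi_t \in [0,1]$ be adapted to a filtration, and let $\bar\xi_i$ be the conditional expectation of $\xi_i$ given the first $i-1$ steps.
If $x \ge y > 0$, then $\Prob(\sum \xi_i \ge x \text{ and } \sum \bar\xi_i \le y) \le (ey/x)^x$.
\end{lemma}

\begin{proof}
For $a \ge 0$, the variable $\exp(a \sum \xi_i - e^a \sum \bar\xi_i)$ has expectation at most $1$.
Apply Markov's inequality with $e^a = x/y$.
\end{proof}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}

We may assume that $H$ is $3$-partite and that all pairs have degree at least~$d$.
Janzer's construction is assembled from cones, in which each edge of a graph of large girth is joined to each of a few apex vertices.
Thus many neighbouring pairs have the same neighbourhood.
We distinguish two cases, according to whether $H$ has a weak form of this property.
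If it does, then we find a tight cycle by a variant of the proof of the Moore bound.
This is the only place where the constant in the definition of $d$ matters.

Otherwise, the neighbourhoods of the pairs close to a typical pair are spread over about $M$ vertices or more, and $M$ is much larger than $\log n$.
We weight the edges so that a logarithmic Sobolev inequality holds.
This is a weighted form of passing to an extremal subgraph, as in the work of Koml\'os and Szemer\'edi~\cite{KomlosSzemeredi} and Tomon~\cite{Tomon}.
We then show that a typical pair can reach most other pairs by tight paths inside a random half of the vertices.
Returning through the other half closes a cycle.

The paths may need more than $d$ vertices, so we cannot avoid repetitions greedily.
We build them in two stages.
First, a self-avoiding random walk reaches a $2^{-d^{0.99}}$ fraction of the pairs.
Here we use planting and a second moment estimate, in the spirit of~\cite{FKNP}.
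Secondly, we let the random set of vertices grow.
The boundary of the reachable set is caused by pivotal vertices, and a pivotal vertex typically affects many more pairs than those to which it is adjacent.
So the reachable set grows faster, by a power of $d$, than the codegree alone would guarantee.

\section{Palettes} \label{sec:palettes}

In this section and the next, $H$ is a non-empty $3$-partite $3$-graph on $n$ vertices in which every pair has degree at least~$d$.
For a pair $\{u,z\}$ and a vertex $x$ in the class of $z$, let
\[ h_{u,z}(x) = \frac{1}{\deg(uz)} \sum_{v \in N(uz) \cap N(ux)} \frac{1}{\deg(uv)}. \]
Note that $\sum_x h_{u,z}(x) = 1$.
Hence the \emph{palette} $\Pi(u,z) = \{x : h_{u,z}(x) \ge 1/M\}$ has size at most~$M$.

Given $x, z \in N(uv)$, we say that \emph{$z$ captures $x$ at $uv$} if $x \in \Pi(u,z) \cap \Pi(v,z)$.
An edge $uvx$ is \emph{bad at $x$} if more than $\eps \deg(uv)$ vertices capture $x$ at~$uv$.
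An edge is \emph{good} if it is bad at none of its three vertices.

\begin{proposition} \label{prop:bad}
If fewer than half of the edges of $H$ are good, then $H$ has a tight cycle.
\end{proposition}

We will deduce this from the following lemma.

\begin{lemma} \label{lem:lists}
Let $D$ be an integer with $D \log D \ge 1000 \log n$.
Let $\Gamma$ be a bipartite graph between subsets of $V_1$ and $V_2$ with $|E(\Gamma)| \ge D |V(\Gamma)| > 0$.
Suppose that each $v \in V(\Gamma)$ is given a set $\Pi(v)$ of size at most $D^{1.2}$, and that each $uv \in E(\Gamma)$ is given a list $\Lambda(uv) \subseteq N(uv) \cap \Pi(u) \cap \Pi(v)$ of size~$D$.
Then $H$ has a tight cycle.
\end{lemma}

\begin{proof}
Suppose not.
We call the vertices of $V_3$ \emph{colours}.
By considering a random partition, we find $V_3 = Z_0 \cup Z_1$ such that there are at least $D^2|E(\Gamma)|/5$ sets $uvzz'$ with $uv \in E(\Gamma)$, $z \in \Lambda(uv) \cap Z_0$ and $z' \in \Lambda(uv) \cap Z_1$.
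While some triple $uvz$ with one colour lies in fewer than $D/10$ of these sets, or some triple $uzz'$ with two colours lies in fewer than $D^{1/2}$ of them, delete all sets containing this triple.
We delete at most
\[ D|E(\Gamma)| \cdot D/10 + |V(\Gamma)| D^{2.4} \cdot D^{1/2} < D^2 |E(\Gamma)|/5 \]
sets, so a non-empty family $\Q$ remains.

Let $b = \lfloor D^{0.1} \rfloor$.
We grow a rooted tree $T \subseteq \Gamma$ level by level, giving each vertex either $0$ or $b$ children.
The root has a colour $z_0$, and each vertex chooses a further colour when it receives children.
Thus a path $x_0 \dotsb x_t$ from the root comes with colours $z_0, \dotsc, z_t$, where $z_{i+1}$ was chosen by~$x_i$.
We require these colours to be distinct and to satisfy
\begin{equation} \label{eq:tree}
x_{i-1}x_i z_{i-1} z_i \in \Q \ \text{ for } 1 \le i \le t, \qquad x_{i-1}x_i z_i z_{i+1} \in \Q \ \text{ for } 1 \le i < t.
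\end{equation}
In particular, they alternate between $Z_0$ and $Z_1$.
To begin, take a triple $x_0z_0z_1$ contained in a member of $\Q$, and give $x_0$ any $b$ children $x_1$ with $x_0x_1z_0z_1 \in \Q$.

Suppose that $T$ has depth $t$, where $1 \le t \le D/20 - 1$, and let $x = x_t$ be as above.
A colour $z$ is \emph{available at $x$} if $x_{t-1}x_tz_tz \in \Q$ and $z \notin \{z_0, \dotsc, z_t\}$.
If moreover $x_t w z_t z \in \Q$, then we call $(x,z,w)$ an \emph{extension}.
At least $D/20$ colours are available at $x$, and each of them gives at least $D^{1/2}$ extensions.

\begin{claim} \label{claim:extensions}
For all $z$ and $w$, there are at most $b+1$ extensions of the form $(x,z,w)$.
\end{claim}

\begin{proof}[Proof of the claim]
Otherwise, as $T$ has maximum degree at most $b+1$, there are extensions $(x,z,w)$ and $(x',z,w)$ such that $x \ne x'$ and the path joining them in $T$ avoids~$w$.
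Let $x_0 \dotsb x_t$ and $x'_0 \dotsb x'_t$ be their paths from the root, with colours $z_i$ and $z'_i$.
Put $x_{t+1} = x'_{t+1} = w$ and $z_{t+1} = z'_{t+1} = z$, and let $f_i = x_{i-1}x_i$ and $f'_i = x'_{i-1}x'_i$.
Let $a < t$ be the depth of the last common ancestor of $x$ and $x'$.
Then $z_{a+1} = z'_{a+1}$, and the edges $f_i, f'_i$ with $a < i \le t+1$ form a cycle in~$\Gamma$.

On this cycle, label $f_i$ with $z_i$ if $i \equiv t+1 \bmod 2$, and label $f'_i$ with $z'_i$ if $i \equiv t \bmod 2$.
Labelled and unlabelled edges alternate.
The labels are distinct, since those of the $f_i$ lie in one of $Z_0, Z_1$ and those of the $f'_i$ lie in the other.
By~\eqref{eq:tree} and the definition of an extension, $z_i \in \Lambda(f_j)$ and $z'_i \in \Lambda(f'_j)$ whenever $|i-j| \le 1$.
As $z_{a+1} = z'_{a+1}$ and $z_{t+1} = z'_{t+1}$, each label lies in the lists of its own edge and of both adjacent edges of the cycle.
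So inserting each label between the two ends of its edge gives a tight cycle in $H$, a contradiction.
\end{proof}

Let $n_i$ be the number of vertices of depth $i$, and assume inductively that $n_{i+1} \ge b n_i/2$ for all $i < t$.
Consider the vertices $x$ of depth $t$ in turn.
If possible, choose a colour $z$ and $b$ extensions $(x,z,w)$ with $w$ not yet in the tree, and make these vertices $w$ the children of~$x$.
The resulting tree has at most $2bn_t$ vertices.
By Claim~\ref{claim:extensions}, at most $2bn_t \cdot D^{1.2}(b+1) \le 4D^{1.4}n_t$ extensions have their vertex $w$ in this tree.
Each childless $x$ of depth $t$ contributes at least $(D/20)(D^{1/2} - b)$ of these extensions.
So at most half of the vertices of depth $t$ are childless, and $n_{t+1} \ge b n_t/2$.

We eventually obtain a level with at least $(b/2)^{\lfloor D/20 \rfloor} > n$ vertices, a contradiction.
\end{proof}

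\begin{proof}[Proof of Proposition~\ref{prop:bad}]
By symmetry, we may assume that at least $|E(H)|/6$ edges are bad at their vertex in~$V_3$.
For an edge $uvz$ with $z \in V_3$, let $c(uvz)$ be the proportion of $N(uv)$ which $z$ captures at~$uv$.
By double counting, $\sum_e c(e) \ge \eps |E(H)|/6$.
So at least $\eps|E(H)|/12$ edges satisfy $c(e) \ge \eps/12$.

For $z \in V_3$, let $\Gamma_z$ be the graph on the vertices which form a pair with $z$, whose edges are the $uv$ with $uvz \in E(H)$ and $c(uvz) \ge \eps/12$.
At most $2|E(H)|/d$ pairs meet $V_3$.
Hence some $z$ satisfies $|E(\Gamma_z)| \ge (\eps d/24)|V(\Gamma_z)| > 0$.
Apply Lemma~\ref{lem:lists} to $\Gamma_z$ with $D = \lfloor \eps d/24 \rfloor$ and $\Pi(v) = \Pi(v,z)$, where $\Lambda(uv)$ consists of $D$ vertices captured by $z$ at~$uv$.
\end{proof}

\section{Weighting the good edges} \label{sec:weighting}

Let $\pi$ be a probability measure on $E(H)$.
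We consider real functions on the support of $\pi$, and take norms and inner products with respect to~$\pi$.
For a pair $p$, let $\pi(p) = \sum_{e \supseteq p} \pi(e)$.
If $\pi(p) > 0$, then $\lambda_p(x) = \pi(p + x)/\pi(p)$ defines a probability measure $\lambda_p$ on $N(p)$; we set $\lambda_p(x) = 0$ for $x \notin N(p)$.
Let $P_i$ be the conditional expectation given $e_i$, that is,
\[ (P_i g)(e) = \sum_{x} \lambda_{e_i}(x) g(e_i + x). \]
This is the orthogonal projection onto the functions of~$e_i$.
Finally, let $\E(g) = \sum_{i=1}^3 \|g - P_i g\|_2^2$.

\begin{lemma} \label{lem:weighting}
Suppose that at least half of the edges of $H$ are good.
Then there is a probability measure $\pi$, supported on good edges, such that
\begin{enumerate}[label={\rm (W\arabic*)}]
\item \label{W1} $\lambda_p(x) \le A/\deg(p) \le A/d$ for all $x$ and all $p$ with $\pi(p) > 0$,
\item \label{W2} $\pi(e) \ge n^{-42}$ whenever $\pi(e) > 0$, and
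\item \label{W3} $\|g\|_2^2 \log( \|g\|_2^2/\|g\|_1^2 ) \le 360 \log n \cdot \E(g)$ for all non-zero functions $g \ge 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta = 1/6$.
For a probability measure $\pi$ on the good edges, define
\[ \psi_i(e) = \min\left\{ \left( \frac{\deg(e_i) \pi(e)}{\pi(e_i)} \right)^{\theta}, 15 \right\}, \qquad
\Phi(\pi) = \Ex_\pi\left[ \sum_{i=1}^3 \psi_i(e) + \frac{\log(1/\pi(e))}{3 \log n} \right]. \]
The function $\Phi$ is continuous, so we may choose $\pi$ to minimise it.
Under the uniform measure, the ratio in the definition of $\psi_i$ is at least $1$ and has mean at most $2$.
Therefore $\Phi(\pi) \le 7$.

Let $\chi_i = \theta \psi_i \one[\psi_i < 15]$.
In the definition of $\Phi$, replace each minimum by the expression which attains it at $\pi$, choosing $15$ in case of a tie.
On the measures with the same support as $\pi$, this gives a smooth function which is at least $\Phi$, with equality at~$\pi$.
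So its partial derivatives at $\pi$, which are
\[ \sum_i (\psi_i + \chi_i - P_i \chi_i)(e) + \frac{\log(1/\pi(e)) - 1}{3\log n}, \]
do not depend on $e$.
Averaging over $e$, we deduce that on the support of $\pi$,
\begin{equation} \label{eq:lagrange}
\sum_i (\psi_i + \chi_i - P_i \chi_i) + \frac{\log(1/\pi)}{3 \log n} = \Phi(\pi).
\end{equation}
Let $\Psi = \max_{i,e} \psi_i(e)$.
Since $\sum_i P_i \chi_i \le \Psi/2$, \eqref{eq:lagrange} gives $\Psi - \Psi/2 \le 7$.
So $\Psi \le 14$, which implies~\ref{W1} and $\chi_i = \theta\psi_i$.
Also, \eqref{eq:lagrange} gives $\log(1/\pi) \le 42 \log n$, which is~\ref{W2}.

For~\ref{W3}, by continuity and scaling we may assume that $g > 0$ and $\|g\|_2 = 1$.
Let $f = g^2$ and $u_i = f/P_i f$.
Expand the inequality $\Phi(f\pi) \ge \Phi(\pi)$, and substitute for $\log(1/\pi)$ using~\eqref{eq:lagrange}.
As $P_i$ is self-adjoint, we get
\[ \frac{\Ex_\pi[f \log f]}{3 \log n} \le \sum_i \Ex_\pi\left[ P_i f \cdot \left( u_i \min\{\psi_i u_i^\theta, 15\} - (1+\theta)\psi_i u_i + \theta \psi_i \right) \right]. \]
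If $u_i \le 4$, then the inner bracket is at most $\theta \psi_i (u_i - 1)^2$, because $u_i^\theta \le 1 + \theta(u_i - 1)$.
If $u_i \ge 4$, then it is at most $15u_i$.
In both cases it is at most $60(\sqrt{u_i} - 1)^2$.
Moreover, $\sqrt{P_i f} \ge P_i g$ implies that
\[ \Ex_\pi\left[ P_i f \cdot (\sqrt{u_i} - 1)^2 \right] = 2 - 2\langle P_i g, \sqrt{P_i f} \rangle \le 2\|g - P_i g\|_2^2. \]
Hence $\Ex_\pi[f \log f] \le 360 \log n \cdot \E(g)$.
Finally, $\Ex_\pi[f \log f] = -2\Ex_\pi[f \log(1/g)] \ge -2 \log \|g\|_1$ by Jensen's inequality.
\end{proof}

The next lemma is the only place where we use the definition of a good edge.
It allows us to replace the bound $A/d$ in~\ref{W1} by $O(1/M)$, at the price of moving to a neighbouring pair.

\begin{lemma} \label{lem:split}
Let $\pi$ be as in Lemma~\ref{lem:weighting} and let $x \in V_i$.
Then there are functions $a_{x,j}$, one for each $j \ne i$, such that for all $e$ in the support of $\pi$,
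\[ \lambda_{e_i}(x) = \sum_{j \ne i} (P_i a_{x,j})(e), \qquad 0 \le a_{x,j}(e) \le 2\lambda_{e_i}(x), \qquad (P_j a_{x,j})(e) \le \frac{2A^2}{M}. \]
\end{lemma}

\begin{proof}
Let $e = e_i + z$.
If $\lambda_{e_i}(x) = 0$ or $z$ captures $x$ at $e_i$, then let both functions vanish at~$e$.
Otherwise, choose $j \ne i$ such that $e_j = \{u,z\}$ and $x \notin \Pi(u,z)$.
Let $\kappa$ be the $\lambda_{e_i}$-measure of the vertices which do not capture $x$ at~$e_i$.
The edge $e_i + x$ is good, so $\kappa \ge 1 - A\eps = 1/2$ by~\ref{W1}.
Set $a_{x,j}(e) = \lambda_{e_i}(x)/\kappa$, and let the other function vanish at~$e$.

The first two properties are immediate.
For the third, let $e_j = \{u,z\}$ with $z \in V_i$.
If $x \in \Pi(u,z)$, then $(P_j a_{x,j})(e) = 0$.
Otherwise, \ref{W1} gives
\[ (P_j a_{x,j})(e) \le \sum_{v \in N(uz) \cap N(ux)} \frac{A}{\deg(uz)} \cdot \frac{2A}{\deg(uv)} = 2A^2 h_{u,z}(x) \le \frac{2A^2}{M}. \qedhere \]
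\end{proof}

\section{The Tur\'an number of tight cycles} \label{sec:main}

From now on, $\pi$ is as in Lemma~\ref{lem:weighting}, and we consider only edges and pairs of positive measure.
Let $m(p) = \pi(p)/3$, which is a probability measure on the pairs.
For a pair $p$ and a vertex set $S$, let $R_p(S)$ be the set of pairs $p'$ such that there is a tight path from $p$ to $p'$ with all its vertices in~$S$.
Let $U_p(S) = \{p' : p' \in R_p(S \cup p')\}$.
Both sets increase with $S$, and $R_p(S) \subseteq U_p(S)$.
Put $s_0 = 2^{-d^{0.99}}$.

\begin{lemma} \label{lem:first}
Choose $p$ according to $m$, independently of $S = S_{1/4}$.
Then $m(R_p(S \cup p)) \ge s_0$ with probability $1 - o(1)$.
\end{lemma}

\begin{lemma} \label{lem:second}
Let $p$ be a pair.
Choose $q$ uniformly from $[1/4, 1/2]$ and let $S = S_q$.
Then the probability that $m(R_p(S)) \ge s_0$ and $m(U_p(S)) \le 0.9$ is $o(1)$.
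\end{lemma}

We first show that these lemmas imply the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:lower}, it is enough to find a tight cycle in any $3$-graph with $n$ vertices and at least $3dn^2$ edges.
A random partition gives a $3$-partite subgraph with at least $2dn^2/3 > d\binom{n}{2}$ edges.
Repeatedly deleting the edges which contain a pair of degree less than $d$ leaves a non-empty $3$-graph $H$ in which all pairs have degree at least~$d$.
By Proposition~\ref{prop:bad}, we may assume that at least half of its edges are good.
Let $\pi$ be given by Lemma~\ref{lem:weighting}.

For each $q \ge 1/4$, the set $S_q \cup p$ is distributed as $S_q$ conditioned on an event of probability at least $1/16$.
So Lemma~\ref{lem:second} also holds with $S \cup p$ in place of~$S$.
Now choose $p$ and $p'$ according to $m$ and let $S = S_{1/2}$, all independently.
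By Lemmas~\ref{lem:first} and~\ref{lem:second} and monotonicity, with probability at least $0.9 - o(1)$ there is a tight path from $p$ to $p'$ inside $S \cup p \cup p'$.
With the same probability, there is a tight path from $p'$ to $p$ inside $(V(H) \setminus S) \cup p \cup p'$.
By~\ref{W1}, the edges containing any given vertex have measure at most $A/d$, so $p \cap p' = \emptyset$ with probability $1 - o(1)$.
Hence these three events can occur together, and then the two paths form a tight cycle.
\end{proof}

\section{Random tight paths} \label{sec:walk}

In this section we prove Lemma~\ref{lem:first}.
By symmetry, we may condition on $p$ lying between $V_1$ and $V_2$.
Let $r = \lceil 2160 \log n \cdot \log(42 \log n) \rceil$ and $L = 2(6r+1)$, so that $L = d^{1+o(1)}$.

The \emph{random walk} is the following sequence $v_0, \dotsc, v_{L+1}$, in which vertices may repeat.
Write $p_t = v_tv_{t+1}$.
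Choose $p_0$ between $V_1$ and $V_2$ with probability $\pi(p_0)$, and then choose each $v_{t+2}$ according to~$\lambda_{p_t}$.
The probability of a given sequence $\mathbf{v}$ is
\[ \mu(\mathbf{v}) = \prod_{t=1}^{L} \pi(v_{t-1}v_tv_{t+1}) \Big/ \prod_{t=1}^{L-1} \pi(p_t). \]
So the walk can also be generated backwards, choosing $v_{t-1}$ according to~$\lambda_{p_t}$.
Write $P^{(t)} = P_i$, where $V_i$ is the class which $p_t$ misses.

\subsection{Mixing}

The first lemma is a standard consequence of an inequality such as~\ref{W3}; compare~\cite{DSC, GMT}.

\begin{lemma} \label{lem:mixing}
For all $0 \le t \le L/2$ and all pairs $p, p'$, we have $\Prob(p_t = p,\ p_{t + L/2} = p') \le 3\pi(p)\pi(p')$.
\end{lemma}

\begin{proof}
Let $f_0 \ge 0$ with $\|f_0\|_1 = 1$.
Apply $P_1, P_2, P_3$ successively in any order, to obtain $f_1, f_2, f_3$.
Then $\Delta = \|f_0\|_2^2 - \|f_3\|_2^2$ equals $\sum_j \|f_j - f_{j-1}\|_2^2$.
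As $f_j$ lies in the range of the $j$th projection used, $\E(f_0) \le \sum_j \|f_0 - f_j\|_2^2 \le 6\Delta$.
Together with~\ref{W3}, this gives
\[ \log \|f_3\|_2^2 \le \left( 1 - \frac{1}{2160 \log n} \right) \log \|f_0\|_2^2. \]
Let $f_p(e) = \one[p \subseteq e]/\pi(p)$.
By~\ref{W2}, $\log \|f_p\|_2^2 \le 42 \log n$.
So $r$ such rounds reduce the squared norm of $f_p$ to at most~$3$.
If $p$ and $p'$ lie between the appropriate classes, then the probability in the statement is
\[ \pi(p)\pi(p') \langle f_{p'}, P^{(t+6r)} \dotsb P^{(t+1)} f_p \rangle. \]
Move $3r$ of the projections to the other side and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Large deviations}

We will compare the walk with a process whose density relative to it is exponentially large.
For this we need strong tail bounds.

\begin{lemma} \label{lem:deviation}
Let $\omega_x \in [-1,1]$, for $x \in V(H)$, be independent random variables with mean zero, which are also independent of the walk.
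Then
\[ \Prob\left( \sum_{t=0}^L \Big| \sum_x \omega_x \lambda_{p_t}(x) \Big| > 2d^{0.96} \right) \le \exp(-d^{0.97}/2). \]
\end{lemma}

\begin{proof}
For $j \ne i$, let $W_{ij} = |\sum_{x \in V_i} \omega_x a_{x,j}|$.
By Lemma~\ref{lem:split}, $W_{ij} \le 2$ and
\begin{equation} \label{eq:W}
\Big| \sum_x \omega_x \lambda_{e_i}(x) \Big| \le \sum_{j \ne i} (P_i W_{ij})(e).
\end{equation}
We have $\sum_x a_{x,j}(e)^2 \le 4A/d$, so $\Ex W_{ij}(e) = O(d^{-1/2})$.
Changing $\omega_x$ changes $(P_j W_{ij})(e)$ by at most $2(P_j a_{x,j})(e)$, and the squares of these numbers sum to $O(1/M)$.
By the bounded differences inequality, $(P_j W_{ij})(e) > 2d^{-0.045}$ with probability $\exp(-\Omega(d^{1.01}))$.
There are at most $n^3$ edges, so with probability at least $1 - e^{-d}$,
\begin{equation} \label{eq:typical}
P_j W_{ij} \le 2d^{-0.045} \quad \text{everywhere, for all } j \ne i.
\end{equation}

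Fix $\omega$ satisfying~\eqref{eq:typical}.
Let $\phi_i = \sum_{j \ne i} P_i \min\{d^{0.01} W_{ij}, 1/200\}$, so that $0 \le \phi_i \le 1/100$.
Let $\alpha = 8d^{-0.035}$.
If $g = P_i g$, then $g^2 \le 2(P_jg)^2 + 2(g - P_jg)^2$ and~\eqref{eq:typical} give
\begin{equation} \label{eq:hardy}
\langle \phi_i g, g \rangle = \sum_{j \ne i} \Ex_\pi\left[ \min\{d^{0.01}W_{ij}, 1/200\} g^2 \right] \le \alpha \|g\|_2^2 + \frac{\E(g)}{100}.
\end{equation}
Write $\phi^{(t)} = \phi_i$ when $P^{(t)} = P_i$, and view it as a function of $p_t$.
Let $Y = \sum_{t=0}^L \phi^{(t)}(p_t)$.
Define $f_{-1} = 1$, $g_t = P^{(t)} f_{t-1}$ and $f_t = \exp(\phi^{(t)}) g_t$.
Then $\Ex[e^Y \mid \omega] = \|f_L\|_1$.

Put $\Delta_t = \|f_{t-1} - g_t\|_2^2$ and $\eta_t = \langle \phi^{(t)} g_t, g_t \rangle$.
As $\phi^{(t)} \le 1/100$,
\begin{equation} \label{eq:step}
\|f_t\|_2^2 \le \|f_{t-1}\|_2^2 - \Delta_t + 3\eta_t \qquad \text{and} \qquad \|f_t - g_t\|_2^2 \le \eta_t/3.
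\end{equation}
Note that $\E(g_0) = 0$.
For $t \ge 1$, the functions $g_t, f_{t-1}, f_{t-2}$ lie in the ranges of the three projections, one in each.
So
\[ \E(g_t) \le \|g_t - f_{t-1}\|_2^2 + \|g_t - f_{t-2}\|_2^2 \le 4\Delta_t + 3\Delta_{t-1} + \eta_{t-1}. \]
Substituting this into~\eqref{eq:hardy} and summing, we get $3\sum_{s \le t} \eta_s \le \sum_{s \le t} (4\alpha \|g_s\|_2^2 + \Delta_s)$.
Now~\eqref{eq:step} gives $\|f_t\|_2^2 \le 1 + 4\alpha \sum_{s=0}^{t} \|f_{s-1}\|_2^2$, and so $\|f_L\|_2^2 \le (1 + 4\alpha)^{L+1} \le \exp(d^{0.965 + o(1)})$.
By Markov's inequality, $Y > d^{0.97}$ with probability at most $\exp(-(1 - o(1))d^{0.97})$.

By~\eqref{eq:W}, the sum in the statement is at most $d^{-0.01} Y + Y'$, where $Y'$ is the contribution of the values $W_{ij}(e)$ which exceed $d^{-0.01}/200$.
For each $e$, this happens with probability $\exp(-\Omega(d^{0.98}))$ over the choice of $\omega$, by the bounded differences inequality.
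As $\omega$ is independent of the walk, $\Prob(Y' \ge 1) \le \Ex Y' \le \exp(-\Omega(d^{0.98}))$.
Adding the three error probabilities completes the proof.
\end{proof}

Let $w(x) = \sum_{t=0}^L \lambda_{p_t}(x)$.
We say that the walk is \emph{tame} if $\sum_x w(x)^2 \le d^{0.962}$.
Let $\beta_t = \lambda_{p_t}(\{v_0, \dotsc, v_{t-1}\})$, which is the probability that the next step repeats a vertex.
Put $B = d^{0.964}$.

\begin{lemma} \label{lem:tame}
Let $S = S_{1/4}$ be independent of the walk.
With probability at least $1 - e^{-25B}$,
\begin{enumerate}[label={\rm (\roman*)}]
\item the walk is tame,
\item $\sum_t |\lambda_{p_t}(S) - 1/4| \le B$, and $\lambda_{p_t}(S) \ge 3/16$ for all $t$, and
\item $\sum_t \beta_t \le 2B$, and $\beta_t \le 1/16$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let the $\omega_x$ be uniformly random signs, and fix a walk which is not tame.
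Since $w(x) \le A(L+1)/d = d^{o(1)}$, there are $\lceil 5d^{0.96} \rceil$ disjoint vertex sets, on each of which $\sum w(x)^2 \ge 1$.
By the Paley--Zygmund inequality, the sum of $\omega_x w(x)$ over one such set is at least $1/2$ with probability at least $1/12$.
The sum over the remaining vertices is non-negative with probability at least $1/2$.
So the event in Lemma~\ref{lem:deviation} has conditional probability at least $\exp(-O(d^{0.96}))$.
Therefore (i) fails with probability at most $\exp(-d^{0.97}/3)$.

For the first part of (ii), apply Lemma~\ref{lem:deviation} with $\omega_x = \one[x \in S] - 1/4$.
The second part fails with probability $e^{-\Omega(d)}$, by~\ref{W1} and the bounded differences inequality.

For (iii), generate the walk backwards.
For $s < L$, let $\xi_s = \min\{1, \sum_{t > s} \lambda_{p_t}(v_s)\}$.
By considering the first occurrence of each vertex, and treating those with $w(x) > 1$ separately, we see that $\sum_t \beta_t \le \sum_s \xi_s + \sum_x w(x)^2$.
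The conditional expectations of the $\xi_s$ sum to at most
\[ \sum_s \sum_x \lambda_{p_{s+1}}(x) \sum_{t > s} \lambda_{p_t}(x) \le \sum_x w(x)^2. \]
By Lemma~\ref{lem:martingale}, the probability that the walk is tame and $\sum_t \beta_t > 2B$ is at most $(e d^{-0.002})^B$.

Finally, fix $t$ and consider the variables $(d/A)\lambda_{p_t}(v_s) \in [0,1]$ for $s < t$.
Their sum is at least $(d/A)\beta_t$.
On a tame walk, their conditional expectations sum to at most
\[ \frac{d}{A} \sum_x \lambda_{p_t}(x) w(x) \le \frac{d}{A} \left( \frac{A}{d} \cdot d^{0.962} \right)^{1/2} = o(d). \]
By Lemma~\ref{lem:martingale}, the probability that the walk is tame and $\beta_t > 1/16$ is $e^{-\Omega(d)}$.
All these error probabilities add up to less than $e^{-25B}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:first}}

Given $p_0$ and $S$, define
\[ \nu(p) = 4^L \sum_{\mathbf{v}} \mu(\mathbf{v} \mid p_0), \]
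where the sum is over all tame walks from $p_0$ to $p$ with distinct vertices and $v_2, \dotsc, v_{L+1} \in S$.
Then $\nu$ is supported on $R_{p_0}(S \cup p_0)$.
We will show that its total mass is not too small and that it is well spread.

\begin{claim} \label{claim:mass}
With probability $1 - o(1)$, $\sum_p \nu(p) \ge e^{-24B}/2$.
\end{claim}

\begin{proof}[Proof of the claim]
Given $p_0$ and $S$, run the following process.
At step $t$, where $0 \le t < L$, let $\rho_t = \lambda_{p_t}(S \setminus \{v_0, \dotsc, v_{t-1}\})$.
The process fails if
\begin{equation} \label{eq:fail}
\rho_t < 1/8 \qquad \text{or} \qquad \sum_{s \le t} (1/4 - \rho_s)^+ > 3B.
\end{equation}
Otherwise, it picks $v_{t+2} \in S \setminus \{v_0, \dotsc, v_{t-1}\}$ with probability $\lambda_{p_t}(v_{t+2})/\rho_t$.
After $L$ steps, it also fails if the resulting walk is not tame.

If $t$ steps have been completed, then
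\begin{equation} \label{eq:density}
\prod_{s < t} \frac{1}{\rho_s} \le 4^t \exp\Big( 8 \sum_{s < t} (1/4 - \rho_s)^+ \Big) \le 4^t e^{24B}.
\end{equation}
Fixed distinct vertices $v_2, \dotsc, v_{t+1}$ all lie in $S$ with probability $4^{-t}$, and conditioning on this event amounts to adding them to~$S$.
Hence the probability of failing at step $t$ is at most $e^{24B}$ times the probability that~\eqref{eq:fail} holds for the ordinary random walk and the set $S \cup \{v_2, \dotsc, v_{t+1}\}$, where $S$ is independent of the walk.
In that setting $\rho_s \ge \lambda_{p_s}(S) - \beta_s$, so~\eqref{eq:fail} contradicts (ii) or (iii) of Lemma~\ref{lem:tame}.
In the same way, the probability of failing at the end is at most $e^{24B}$ times the probability that (i) fails.
So the process fails with probability at most $(L+1)e^{-B} = o(1)$.

Therefore, with probability $1 - o(1)$, $p_0$ and $S$ are such that the process succeeds with probability at least $1/2$.
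By~\eqref{eq:density}, its probability of success is at most $e^{24B} \sum_p \nu(p)$.
\end{proof}

\begin{claim} \label{claim:moment}
For each $p_0$, $\Ex \sum_p \nu(p)^2/\pi(p) \le \exp(d^{0.981 + o(1)})$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix a walk $\mathbf{v}$ from $p_0$ to $p$ with distinct vertices, and let $Z = \{v_2, \dotsc, v_{L+1}\}$.
Let $\mathbf{v}'$ be a tame walk from $p_0$ to $p$ with distinct vertices, and suppose that exactly $c(\mathbf{v}')$ of $v'_2, \dotsc, v'_{L+1}$ lie in~$Z$.
Then $Z \cup \{v'_2, \dotsc, v'_{L+1}\} \subseteq S$ with probability $4^{-2L + c(\mathbf{v}')}$.
So it suffices to prove the stated bound for
\begin{equation} \label{eq:overlap}
\sum_{\mathbf{v}'} \frac{\mu(\mathbf{v}')}{\pi(p_0)\pi(p)} 4^{c(\mathbf{v}')}.
\end{equation}
Let $c_1$ count the $0 \le t < L/2$ with $v'_{t+2} \in Z$, and let $c_2$ count the $L/2 < t \le L$ with $v'_{t-1} \in Z$.
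Then $4^{c(\mathbf{v}')} \le 4^{c_1 + c_2 + 2} \le 8(16^{c_1} + 16^{c_2})$.
Put $B' = (L d^{0.962})^{1/2} = d^{0.981 + o(1)}$.
By tameness and the Cauchy--Schwarz inequality, $\sum_t \lambda_{p'_t}(Z) \le B'$.
Hence
\[ 16^{c_1} \le e^{15B'} \prod_{t < L/2} 16^{\one[v'_{t+2} \in Z]} \exp(-15\lambda_{p'_t}(Z)). \]
For the random walk started at $p_0$, each factor in the product has conditional expectation at most~$1$.
Given the first half of the walk, it ends at $p$ with probability at most $3\pi(p)$, by Lemma~\ref{lem:mixing}.
So the terms involving $c_1$ contribute at most $24e^{15B'}$ to~\eqref{eq:overlap}.
The same holds for $c_2$, by generating the walk backwards from~$p$.
\end{proof}

By the Cauchy--Schwarz inequality,
\[ 3m(R_{p_0}(S \cup p_0)) \ge \Big( \sum_p \nu(p) \Big)^2 \Big/ \sum_p \frac{\nu(p)^2}{\pi(p)}. \]
By Claims~\ref{claim:mass} and~\ref{claim:moment} and Markov's inequality, with probability $1 - o(1)$ the right-hand side is at least $\exp(-d^{0.981 + o(1)}) \ge 3s_0$.
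This proves Lemma~\ref{lem:first}. \qed

\section{Reaching most pairs} \label{sec:reach}

In this section we prove Lemma~\ref{lem:second}.
Fix the starting pair and omit it from the notation, writing $R(S)$ and $U(S)$.

\subsection{Smoothing}

Let $\delta = d^{-0.995}$.
Choose $q$ uniformly from $[1/4,1/2]$ and let $S = S_q$.
Obtain $S'$ from $S$ by resampling each vertex independently with probability $\delta$, so that $S'$ is also distributed as~$S_q$.
Given $q$, the sets $S \cup S'$ and $S \cap S'$ are distributed as $S_{q \pm \delta q(1-q)}$.
Integrating over $q$, we see that if $f$ is an increasing function with values in an interval of length $\ell$, then
\begin{equation} \label{eq:window}
\Ex[f(S \cup S') - f(S \cap S')] \le 8\delta \ell.
\end{equation}
For a function $f$ of vertex sets, let $\tilde f(S) = \Ex[f(S') \mid q, S]$.

Fix $0 < s \le 1$.
For a pair $p$, a vertex $x$ and an edge $e$, define
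\begin{align*}
X_p(S) &= \one[\, p \in R(S \cup p) \text{ and } m(R(S \cup p)) \le s \,], \\
I_{p,x}(S) &= |X_p(S + x) - X_p(S - x)|, \\
G_e(S) &= \one[\, X_{e_1}(S), X_{e_2}(S), X_{e_3}(S) \text{ are not all equal} \,].
\end{align*}
Note that $X_p$ does not depend on $S \cap p$, and that neither $I_{p,x}$ nor $\tilde I_{p,x}$ depends on whether $x \in S$.
Let $\gamma(S) = \sum_e \pi(e) \tilde G_e(S)^2$.
The next lemma is the heart of the argument.
Without Lemma~\ref{lem:split} it would give only $O(s/d)$, which is not enough.

\begin{lemma} \label{lem:energy}
For all $0 < s \le 1$, we have $\Ex \gamma(S) = O(s d^{-1.002})$.
\end{lemma}

\begin{proof}
We begin with four estimates.
Let $e = abc$, written in cyclic order, and let $T = S \setminus e$.
Suppose that $X_{ab}(T) = X_{ab}(T + c) = 1$.
Then there is a tight path to $ab$ inside $T + a + b$, which can be extended by $c$, and moreover $m(R(T \cup e)) \le s$.
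So $X_{bc}(T + a) = 1$.
It follows that $X_{ab} - X_{bc} \le I_{ab,c} + I_{bc,a}$, and therefore
\begin{equation} \label{eq:boundary}
\tilde G_e \le \sum_{x \in e} \tilde I_{e - x, x}.
\end{equation}

Secondly, for all $i, j$ and $x$ we have $I_{e_i,x}(S) \le I_{e_j,x}(S) + G_e(S+x) + G_e(S-x)$.
As $x$ is resampled with probability at most $1/2$, this gives
\begin{equation} \label{eq:move}
\tilde I_{e_i,x}(S) \le \tilde I_{e_j,x}(S) + 2\tilde G_e(S + x) + 2 \tilde G_e(S - x).
\end{equation}

Thirdly, the function $f(S) = X_p(S) + 2 \cdot \one[m(R(S \cup p)) > s]$ is increasing, takes values in $[0,2]$ and satisfies $I_{p,x}(S) \le f(S+x) - f(S-x)$.
Given $q$ and $S$, the variables $\one[x \in S']$ are independent, with variances $\sigma_x^2 \ge \delta/8$.
The covariance of $f(S')$ and $\one[x \in S']$ is at least $\sigma_x^2 \tilde I_{p,x}(S)$.
Bessel's inequality gives $\sum_x \sigma_x^2 \tilde I_{p,x}(S)^2 \le \Var f(S') \le 1$.
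Hence, for all $p$, $q$ and $S$,
\begin{equation} \label{eq:thin}
\sum_x \tilde I_{p,x}(S)^2 \le 8/\delta.
\end{equation}

Fourthly, let $\phi(S) = m(R(S))$ if this is at most $s$, and $\phi(S) = 2s$ otherwise.
For each $x$,
\[ \sum_{p \subseteq S - x} m(p) I_{p,x}(S) \le \phi(S + x) - \phi(S - x). \]
Indeed, if $m(R(S+x)) \le s$, then only pairs in $R(S+x) \setminus R(S-x)$ contribute.
Otherwise, only pairs in $R(S-x)$ contribute, and they do so only if $m(R(S-x)) \le s$.
Now $I_{p,x}$ vanishes if $x \in p$.
It is also independent, given $q$, of the event $p \subseteq S$, which has probability at least $1/16$.
By the Margulis--Russo formula, $\sum_x \Ex[\phi(S_q + x) - \phi(S_q - x)]$ is the derivative of $\Ex \phi(S_q)$ with respect to~$q$.
Integrating over $q$, we obtain
\begin{equation} \label{eq:influence}
J := \Ex \sum_p \pi(p) \sum_x \tilde I_{p,x} = \Ex \sum_p \pi(p) \sum_x I_{p,x} = O(s).
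\end{equation}

We now combine these estimates.
By~\eqref{eq:boundary},
\[ \Ex \gamma \le 3 \Ex \sum_p \pi(p) \sum_x \lambda_p(x) \tilde I_{p,x}^2. \]
Let $\tau = d^{-0.002}$.
By~\ref{W1}, the terms with $\tilde I_{p,x} < \tau$ contribute $O(\tau J/d)$.
By Lemma~\ref{lem:split} and~\eqref{eq:move}, the other terms contribute at most
\begin{equation} \label{eq:large}
9 \Ex \sum_{i \ne j} \sum_e \pi(e) \sum_{x \in V_i} a_{x,j}(e) \one[\tilde I_{e_i,x} \ge \tau] \left( \tilde I_{e_j,x}^2 + 4\tilde G_e(S+x)^2 + 4\tilde G_e(S-x)^2 \right).
\end{equation}
Since $\tilde I_{e_j,x} \le 1$ depends on $e$ only through $e_j$, and $P_j a_{x,j} \le 2A^2/M$, the first term in the bracket contributes $O(J/M)$.
The indicator in~\eqref{eq:large} does not depend on whether $x \in S$, so
\[ \Ex\left[ \one[\tilde I_{e_i,x} \ge \tau] \left( \tilde G_e(S+x)^2 + \tilde G_e(S-x)^2 \right) \right] \le 4 \Ex\left[ \one[\tilde I_{e_i,x} \ge \tau] \tilde G_e(S)^2 \right]. \]
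By~\eqref{eq:thin}, the indicator is non-zero for at most $8/(\delta \tau^2)$ vertices~$x$.
As $a_{x,j} \le 2A/d$, the last two terms in the bracket contribute $O(\Ex \gamma/(d \delta \tau^2)) = O(d^{-0.001}) \Ex \gamma$.
Altogether,
\[ \Ex \gamma \le O(\tau/d + 1/M) J + o(1) \Ex \gamma, \]
and the lemma follows from~\eqref{eq:influence}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:second}}

For a given $s$, let $g(e) = \max_i \tilde X_{e_i}(S)$.
Then $|g(e) - \tilde X_{e_i}(S)| \le \tilde G_e(S)$ for each $i$, and so
\begin{equation} \label{eq:energy}
\E(g) \le 3\gamma(S).
\end{equation}
The lemma follows from the two claims below, since $R(S) \subseteq U(S)$.

\begin{claim}
The probability that $s_0 \le m(R(S)) \le 1/\log d$ is $o(1)$.
\end{claim}

\begin{proof}[Proof of the claim]
Say that $(q,S)$ is \emph{stable} if $m(R(S \cup S')) \le 2m(R(S \cap S'))$ with probability at least $1/2$ over the choice of~$S'$.
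Apply~\eqref{eq:window} to $f(S) = \log_2 \max\{m(R(S)), s_0/2\}$.
It shows that the probability that $m(R(S)) \ge s_0$ and $(q,S)$ is not stable is $O(\delta d^{0.99}) = o(1)$.

Let $s = 2^{-j}$, where $j$ is an integer with $s_0 \le s \le 4/\log d$.
Let $\mathcal{A}_j$ be the event that $(q,S)$ is stable and $s/4 < m(R(S)) \le s/2$.
Suppose that $\mathcal{A}_j$ holds.
Then, with probability at least $1/2$, we have $m(R(S')) \le s$ and $m(R(S \cap S')) \ge m(R(S))/2$.
In this case, $X_p(S') = 1$ for all $p \in R(S \cap S')$.
So $\sum_{p \in R(S)} m(p) \tilde X_p(S) \ge m(R(S))/4$, and by the Cauchy--Schwarz inequality,
\[ \|g\|_2^2 \ge \sum_p m(p) \tilde X_p(S)^2 \ge m(R(S))/16 \ge s/64. \]
On the other hand,
\[ \Ex \|g\|_1 \le 3 \Ex \sum_p m(p) X_p(S) \le 48 \Ex \sum_{p \subseteq S} m(p) X_p(S) \le 48 s. \]
So $\|g\|_1 > s^{3/4}$ with probability at most $48s^{1/4}$.
If $\mathcal{A}_j$ holds and $\|g\|_1 \le s^{3/4}$, then~\ref{W3} and~\eqref{eq:energy} give $\gamma(S) = \Omega(js/\log n)$.
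By Lemma~\ref{lem:energy} and Markov's inequality,
\[ \Prob(\mathcal{A}_j) = O\left( 2^{-j/4} + \frac{\log n}{j d^{1.002}} \right). \]
The sum of these bounds over $\log_2 \log d - 2 \le j \le d^{0.99}$ is $o(1)$, as required.
\end{proof}

\begin{claim}
The probability that $1/\log d \le m(U(S)) \le 0.9$ is $o(1)$.
\end{claim}

\begin{proof}[Proof of the claim]
Take $s = 1$, so that $X_p(S) = \one[p \in U(S)]$.
Applying~\eqref{eq:window} to $m(U(S))$ gives
\[ \Ex \sum_p m(p) (X_p(S) - \tilde X_p(S))^2 \le \Ex \sum_p m(p) |X_p(S) - X_p(S')| \le 8\delta. \]
The left-hand side of~\ref{W3} is at least $\|g\|_2^2 - \|g\|_1^2 = \Var_\pi g$.
So $\Var_\pi g = O(\gamma(S) \log n)$ by~\eqref{eq:energy}.
A pair with distribution $m$ can be obtained by choosing $e$ according to $\pi$ and then one of its three pairs uniformly.
Comparing $X_p(S)$ with $\tilde X_p(S)$, then with $g(e)$ and then with $\|g\|_1$, we get
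\begin{align*}
\Ex\big[ m(U(S))(1 - m(U(S))) \big] &\le \Ex \sum_p m(p) (X_p(S) - \|g\|_1)^2 \\
&\le 3\left( 8\delta + \Ex \gamma + \Ex \Var_\pi g \right) \le d^{-0.002 + o(1)},
\end{align*}
where the last step uses Lemma~\ref{lem:energy}.
The claim follows from Markov's inequality.
\end{proof}

This completes the proof of Lemma~\ref{lem:second}, and hence of Theorem~\ref{thm:main}. \qed

\section{Remarks and further directions} \label{sec:remarks}

Theorem~\ref{thm:main} concerns only $3$-graphs, and we have not determined the order of $\ex(n, \C^k)$ for any $k \ge 4$.
We expect that Theorem~\ref{thm:lower} is always tight.

\begin{conjecture} \label{conj:general}
For each fixed $k \ge 4$, $\ex(n, \C^k) = \Theta(n^{k-1} \log n/\log\log n)$.
\end{conjecture}

The main obstacle is Lemma~\ref{lem:lists}.
Its proof uses the fact that two paths in a graph which split and meet again give a cycle.
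This fails for tight paths in higher uniformity.
For $k \ge 4$, the analogous step asks for a tight cycle of length $O(\log n/\log\log n)$ in a $(k-1)$-graph whose codegrees are comparable to this length.
Thus Conjecture~\ref{conj:general} appears to be closely related to the following question, which our methods do not answer.

\begin{question}[Conlon, see~\cite{MPS}]
Given $k \ge 3$, is there a constant $c$ such that $\ex(n, C^k_s) = O(n^{k-1+c/s})$ for all $s > k$ divisible by $k$?
\end{question}

Finally, we have made no attempt to optimise the constant in Theorem~\ref{thm:main}.

\begin{question}
Does $\ex(n, \C^3) \log\log n/(n^2 \log n)$ converge, and if so, what is its limit?
\end{question}

\end{document}
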